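\documentclass[a4paper,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm,enumerate,geometry}
\usepackage[hidelinks]{hyperref}

\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\scal}{\mathrm{scal}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dvg}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\n}{\nabla}
\newcommand{\Lie}{\mathcal L}
\newcommand{\HH}{\mathcal H}
\newcommand{\KK}{\mathcal K}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Mb}{\overline M}
\newcommand{\Mt}{\widetilde M}
\newcommand{\ldr}[1]{\langle #1\rangle}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
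\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\title[A stable instanton with generic holonomy]{A linearly stable gravitational instanton with generic holonomy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53C25; Secondary 58J50, 53C29, 35K08}
\keywords{Lichnerowicz Laplacian, Ricci-flat manifolds, linear stability, holonomy}

\begin{document}

\begin{abstract}
We consider the Lichnerowicz Laplacian on complete Ricci-flat four-manifolds. It is non-negative if there is a parallel spinor, and a well-known question asks whether non-negativity conversely forces special holonomy. We show that it does not: there is a linearly stable, complete, Ricci-flat spin four-manifold with quadratic curvature decay, finite energy and restricted holonomy $\mathrm{SO}(4)$. It is a quotient of the Riemannian periodic Schwarzschild metric, and its double cover has exactly one unstable mode. The main step is to prove that all unstable modes on its finite covers are torus invariant. The proof combines a monotonicity principle for the Fourier modes of a static metric with a Riemann--Hilbert problem on the orbit space. It uses no numerical computation.
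\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $(M,g)$ be a complete Ricci-flat manifold. The Lichnerowicz Laplacian is the Schr\"odinger operator $\Delta_L=\n^*\n-2\mathring R$ on symmetric $2$-tensors, where $\mathring R$ is the natural action of the curvature tensor. Up to a gauge term, the heat equation
\[
\partial_th+\Delta_Lh=0
\]
is the linearized Ricci flow. One calls $g$ \emph{linearly stable} (or semistable) if $(\Delta_Lh,h)_{L^2}\geq0$ for all $h\in C_c^\infty$, and \emph{unstable} otherwise.

If $g$ has a parallel spinor, then $\Delta_L$ is a restriction of the square of a twisted Dirac operator, so $g$ is linearly stable \cite{Wan91,DWW05}. On asymptotically locally Euclidean (ALE) manifolds, Kr\"oncke and Petersen used this factorization to prove decay estimates for $e^{-t\Delta_L}$ \cite{KPa} and stability under Ricci flow \cite{KPb}. It is natural to ask how much of this structure is needed:
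\begin{enumerate}[(i)]
\item Does a linearly stable Ricci-flat metric have special holonomy?
\item Does linear stability pass to finite covers, as it does in the presence of a parallel spinor?
\end{enumerate}
Question (i) is stated as a folklore question in \cite{BO}, see also \cite{Ach20}. For \emph{gravitational instantons}, that is, complete Ricci-flat four-manifolds with quadratic curvature decay, Ozuch \cite{Ozu} asks whether linear stability implies that the metric is locally hyperk\"ahler.

The previous results in dimension four point towards a positive answer. The Riemannian Schwarzschild metric is unstable \cite{GPY82}. So are the Kerr, Taub-bolt and Chen--Teo metrics \cite{BO}. An asymptotically locally flat instanton with a bounded Killing field is linearly stable only if it is locally hyperk\"ahler \cite{Ozu}. Stable Ricci-flat cones without special holonomy exist in dimensions $n\geq10$ \cite{Kro17}, but they have no four-dimensional analogue.

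The purpose of this paper is to answer both questions in the negative for gravitational instantons.

\subsection{Geometric setup}

Let $(\rho,z)\in(0,\infty)\times\R$ and $\phi_1,\phi_2\in\R/2\pi\Z$. With $K_0$ the modified Bessel function, put
\begin{equation}\label{eq:U}
U:=-\frac2\pi\sum_{l=1,3,5,\dots}\frac{K_0(l\rho)\sin (lz)}{l},\qquad a_1:=\rho^{1/2}e^{U},\qquad a_2:=\rho^{1/2}e^{-U}.
\end{equation}
Since $U_{\rho\rho}+\rho^{-1}U_\rho+U_{zz}=0$, there is a function $\nu$ with
\begin{equation}\label{eq:nu}
d\nu=\Big(\rho(U_\rho^2-U_z^2)-\frac1{4\rho}\Big)d\rho+2\rho U_\rho U_z\,dz.
\end{equation}
These are Weyl's equations for a static axisymmetric vacuum metric, so
\begin{equation}\label{eq:metric}
g:=g_\Sigma+a_1^2d\phi_1^2+a_2^2d\phi_2^2,\qquad g_\Sigma:=e^{2\nu}(d\rho^2+dz^2),
\end{equation}
is Ricci-flat. For the right additive constant in $\nu$, its completion $\Mt$ is a smooth manifold, see Lemma \ref{le:regular}. The set $\{\rho=0\}$ is an infinite chain of two-spheres, which meet at $z\in\pi\Z$. The field $\partial_{\phi_1}$ vanishes on the spheres with $\sin z\geq0$, and $\partial_{\phi_2}$ vanishes on the others.

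This metric is not new. It is the Riemannian form of a periodic black hole of Myers \cite{Mye87} and Korotkin--Nicolai \cite{KN94}, studied by Khuri, Reiris, Weinstein and Yamada \cite{KRWY24}. That periodic quotients of such metrics are gravitational instantons is noted in \cite{LS}.

The group $G:=\mathrm O(2)\times\mathrm O(2)$ acts isometrically on the two angles. Since $U(\rho,z+\pi)=-U(\rho,z)$, the screw motion
\[
\tau(\rho,z,\phi_1,\phi_2):=(\rho,z+\pi,\phi_2,-\phi_1)
\]
is an isometry as well. It preserves the orientation and generates a free and proper action of $\Z$.

\begin{definition}
For $j\in\N$, let $M_j:=\Mt/\ldr{\tau^j}$. We write $M:=M_1$.
\end{definition}

\subsection{Main results}

Our first main result is the following:

\begin{thm}[Stability with generic holonomy]\label{thm:main}
The manifold $(M,g)$ is a complete Ricci-flat spin four-manifold. Its curvature decays quadratically and lies in $L^2$, and its restricted holonomy group is $\mathrm{SO}(4)$. It is linearly stable:
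\[
(\Delta_Lh,h)_{L^2}\geq0\qquad\text{for all }h\in C_c^\infty(S^2M).
\]
\end{thm}

The stability assertion is the case $j=1$ of our second main result:

\begin{thm}[Unstable modes are symmetric]\label{thm:index}
Let $j\in\N$.
\begin{enumerate}[(i)]
\item Every $L^2$-eigentensor of $\Delta_L$ on $M_j$ with negative eigenvalue lifts to a $G$-invariant tensor on $\Mt$.
\item The negative spectrum of $\Delta_L$ on $M_j$ consists of at most $j-1$ eigenvalues, counted with multiplicity.
\item On $M_2$, there is exactly one negative eigenvalue.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:heat}
In every dimension $n\geq4$, there is a complete Ricci-flat spin manifold on which $e^{-t\Delta_L}$ is a contraction semigroup on $L^2$, although no cover of it carries a parallel spinor. On a double cover, the $L^2$-operator norm of $e^{-t\Delta_L}$ grows exponentially.
\end{cor}

\begin{remark}
An identity $\Delta_L=D^*D$ with a differential operator $D$ would lift to $M_2$. Hence the stability of $M$ cannot come from any formula of the type found in \cite{Wan91}.
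\end{remark}

\begin{remark}
The manifold $M$ has fundamental group $\Z$ and quadratic volume growth. Our results do not decide (i) for compact, simply connected or ALE manifolds. Nor do they decide whether simply connected Ricci-flat ALE manifolds without parallel spinors exist, cf.\ \cite{BKN89,KPa}.
\end{remark}

\subsection{Outline of the proof}

We decompose the second variation of the total scalar curvature into Fourier modes with frequencies $(m_1,m_2)$ in the two angles.

For invariant perturbations, we use the gauge in which $\rho$ stays harmonic, as in Brill's proof of positive mass for axisymmetric data \cite{Bri59}. The second variation is then a Dirichlet integral, provided the points $z\in\pi\Z$ on the boundary of the orbit space do not move. On $M$, there is only one such point, and a translation keeps it fixed. This is the reason for passing to the quotient.

The main difficulty lies in the other modes, as \eqref{eq:metric} is given only by an infinite series. We cut the manifold along minimal hypersurfaces and double the pieces, a linear version of the doubling in \cite{GL80}. This reduces the problem to the period $2\pi$. We then show that lowering a frequency cannot remove an instability. This rests on the positivity of the gravitational kinetic energy, known from the Lorentzian theory \cite{BD68,PW15}. It leaves the frequency $(1,0)$, at which diffeomorphisms can displace the zero set of $\partial_{\phi_1}$. This extra freedom leads to a solvable mixed Riemann--Hilbert problem. Together with a version of maximal slicing for the reduced $(2+1)$-dimensional equations, cf.\ \cite{Mon86}, it turns the second variation into a sum of squares.

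\subsection{Structure of the paper}

Section \ref{sec:geometry} describes the geometry of \eqref{eq:metric}, and Section \ref{sec:form} sets up the second variation. In Section \ref{sec:static}, we prove the monotonicity in the frequency. The frequencies $(0,0)$ and $(1,0)$ are treated in Section \ref{sec:low}. The main results are proved in Section \ref{sec:proofs}.

\section{The geometry of the periodic metric}\label{sec:geometry}

We write $w=z+i\rho$ and $\Delta_0=\partial_\rho^2+\partial_z^2$. On functions, we use the sign convention $\Delta=\tr\n^2$. The points $w\in\pi\Z$ are called \emph{corners}. Besides $M_j$, we need the quotients
\[
\Mb_j:=\Mt/(z\sim z+2\pi j),\qquad \Mb:=\Mb_1,
\]
on which $G$ acts. Note that $\Mb_{2j}=M_{4j}$ covers $M_j$. The dense open subset $\{\rho>0\}$ of any of these manifolds is called the \emph{regular part}.

\subsection{Regularity and asymptotics}

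As $\rho\to\infty$, the functions $U$ and $\nu+\frac14\log\rho-c$ decay exponentially with all derivatives, for some constant $c$. In particular, $\nu$ is invariant under $z\mapsto z+\pi$ and $z\mapsto-z$, because $d\nu$ is. Thus $z\mapsto\pi-z$ is an isometry, and so is $z\mapsto-z$ combined with the exchange of the angles.

On the strip $|z|<\pi$, we introduce coordinates $x,y\geq0$ by
\begin{equation}\label{eq:xy}
w=\tfrac12\zeta^2,\qquad\zeta=y+ix,\qquad\text{so that}\quad\rho=xy,\quad z=\tfrac12(y^2-x^2).
\end{equation}
We call a function of $(x,y)$ \emph{even} if it extends to a smooth function which is even in each variable. It is then a smooth function of $(xe^{i\phi_1},ye^{i\phi_2})\in\C^2$.

\begin{lemma}\label{le:regular}
The constant in $\nu$ can be chosen such that
\[
g=e^{2\sigma}(dx^2+dy^2)+e^{2H}x^2d\phi_1^2+e^{-2H}y^2d\phi_2^2,
\]
where $\sigma,H$ are even, $\sigma=H$ on $\{x=0\}$ and $\sigma=-H$ on $\{y=0\}$. Hence $g$ extends smoothly to $\{|z|<\pi\}\subset\C^2$.
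\end{lemma}

\begin{proof}
View $\rho,z$ as cylindrical coordinates on $\R^3$. By \eqref{eq:U}, the distributional Laplacian of $U$ is $\pi\operatorname{sgn}(\sin z)$ times the length measure of the axis. On $|z|<\pi$, the same holds for $U^0:=\frac12\log(x/y)$. Therefore $H:=U-U^0$ is harmonic there and is a smooth function of $(\rho^2,z)$. It is odd in $z$, so $H(0)=0$.

We have $\sigma=\nu+\frac12\log(x^2+y^2)$, $U^0_\rho=z/(2\rho|w|)$ and $U^0_z=-1/(2|w|)$. Inserting this in \eqref{eq:nu} gives
\[
d\sigma=(yH_\rho+xH_z)dx+(yH_z-xH_\rho)dy+\rho(H_\rho^2-H_z^2)d\rho+2\rho H_\rho H_z\,dz.
\]
This form is smooth in $(x,y)$ and invariant under both sign changes, so $\sigma$ is even. It restricts to $dH$ on $\{x=0\}$ and to $-dH$ on $\{y=0\}$. It remains to normalize $\sigma(0)=0$.
\end{proof}

The translates of this chart under the powers of $\tau$ cover $\Mt$. On each quotient, $\rho$ is proper. Up to exponentially small terms, the metric at infinity is the Kasner metric
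\begin{equation}\label{eq:kasner}
ds^2+c_1s^{-2/3}dz^2+c_2s^{4/3}(d\phi_1^2+d\phi_2^2),\qquad s=\tfrac43e^c\rho^{3/4}.
\end{equation}
We put $r:=(1+\rho)^{3/4}$, which is comparable to the distance function at infinity.

\begin{prop}\label{prop:geometry}
The manifold $M$ is complete and spin, with $|\Rm|=O(r^{-2})$ and $\Rm\in L^2$. Its restricted holonomy group is $\mathrm{SO}(4)$.
\end{prop}

\begin{proof}
Completeness and the curvature bounds follow from \eqref{eq:kasner}, which also shows that $g$ is not flat. The manifold $M$ is homotopy equivalent to $\{\rho=0\}$, which is one immersed sphere with one double point. The map $\phi_1\mapsto-\phi_1$ fixes a lift of this sphere and reverses its normal orientation. So the normal bundle is trivial and $w_2(M)=0$.

The same isometry reverses the orientation of $\Mt$ and preserves each torus orbit. Hence $|W^+|=|W^-|$, and neither $W^+$ nor $W^-$ vanishes identically. A locally defined parallel section of $\Lambda^\pm$ would be a K\"ahler form, up to scale, and force $W^\pm=0$. So the restricted holonomy group surjects onto both $\mathrm{SO}(\Lambda^\pm)$. It is therefore $\mathrm{SO}(4)$ or the stabilizer of a vector. In the second case, $g$ would locally split off a line and be flat.
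\end{proof}

\subsection{The Poisson equation}

A tensor $h$ has \emph{frequency} $m\in\N_0$ in $\phi_i$ if $\Lie_{\partial_{\phi_i}}^2h=-m^2h$. We call $h$ \emph{rapid} if it is smooth and decays faster than any power of $r$, with all derivatives. We will use two kinds of totally geodesic hypersurfaces:
\begin{itemize}
\item The \emph{mirrors} $S\subset\Mb_j$ are the components of $\{z\in\frac\pi2+\pi\Z\}$.
\item For $i\in\{1,2\}$, the \emph{slice} $X\subset\Mb$ is the closure of $\{\phi_i=0,\rho>0\}$. Its boundary $B$ is the sphere on which $N:=a_i$ vanishes, and $|\n N|=1$ on $B$.
\end{itemize}

\begin{lemma}\label{le:poisson}
Let $F$ be a rapid function with fixed frequencies on $\Mb_j$, on a mirror or on a slice.
\begin{enumerate}[(i)]
\item If one of the frequencies is non-zero, then $\Delta u=F$ has a rapid solution with the same frequencies. On $X$, we may impose either the Dirichlet or the Neumann condition.
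\item If $F$ has frequency zero on $X$, then $\Delta u=F$, $u|_B=0$ has a solution of frequency zero such that $u-u_\infty$ is rapid for a constant $u_\infty$. If $\int_XNF=0$, then $u_\infty=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Since $a_1^2,a_2^2\leq C(1+\rho)$, functions with a non-zero frequency satisfy
\begin{equation}\label{eq:coercive}
\int(1+\rho)^{-1}u^2\leq C\int|\n u|^2.
\end{equation}
So there is a solution of finite energy. For $p\in\N$, the weights $\omega=\min(R+\rho,L)^p$ satisfy $|\n\log\omega|^2\leq Cp^2R^{-1/2}(1+\rho)^{-1}$. We fix $R$ large, test the equation with $\omega^2u$, apply \eqref{eq:coercive} to $\omega u$ and let $L\to\infty$. This shows that $(1+\rho)^{p-1/2}u\in L^2$ for all $p$. On unit coordinate boxes, the metric, its inverse and their derivatives are polynomially bounded in $\rho$. Local elliptic estimates therefore imply that $u$ is rapid.

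(ii) The level sets of $r$ in $X$ have area comparable to $r^{1/3}$. This gives the Hardy inequality $\int_Xr^{-2}u^2\leq C\int_X|\n u|^2$ for $u|_B=0$, and so a solution of finite energy. Its derivatives are polynomially bounded, so that $\Delta_0u+u_\rho/(2\rho)$ is rapid at infinity. It follows that $u$ minus its $z$-average is rapid, and that the average is $u_\infty+c'\rho^{1/2}$ up to a rapid term. Finiteness of the energy forces $c'=0$. As $\Delta N=0$ on $X$, Green's formula shows that $\int_XNF$ is $-u_\infty$ times the flux of $\n N$ at infinity. This flux is the area of $B$, hence non-zero.
\end{proof}

\section{The second variation of the total scalar curvature}\label{sec:form}

On any of our quotients, let $\HH$ be the Hilbert space of symmetric $2$-tensors with $\int(|\n h|^2+r^{-2}|h|^2)<\infty$. Since $|\Rm|\leq Cr^{-2}$, the quadratic form
\begin{equation}\label{eq:Q}
Q(h):=\int\Big(|\n h|^2-2\ldr{\mathring Rh,h}-2|\dvg h|^2+2\ldr{\dvg h,d\tr h}-|d\tr h|^2\Big)
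\end{equation}
is continuous on $\HH$. For compactly supported $h$, the coefficient of $t^2$ in the total scalar curvature of any compactly supported variation $g+th+O(t^2)$ is $-Q(h)/4$, see \cite[Ch.\ 4]{Bes87}. The linearized scalar curvature is $\ell_g(h)=\dvg(\dvg h-d\tr h)$.

Smooth tensors with compact support in the regular part are dense in $\HH$. Indeed, one first cuts off at infinity and mollifies. Since $\{\rho=0\}$ has codimension two, any bounded $h\in\HH$ is the limit of tensors $\chi(\rho)h$, where $\chi\in C_c^\infty(0,\infty)$ is a logarithmic cutoff near $0$.

For functions $\psi$ with $\psi g\in\HH$, we have
\[
Q(\psi g)=-6\int|d\psi|^2,\qquad Q(h,\psi g)=2\int\ldr{\dvg h-d\tr h,d\psi}.
\]
If $\Pi$ denotes the $L^2$-projection onto the closure of $dC_c^\infty$, it follows that
\[
Q^*(h):=\sup_\psi Q(h+\psi g)=Q(h)+\tfrac23\big\|\Pi(\dvg h-d\tr h)\big\|_{L^2}^2.
\]
Thus $Q^*$ is a continuous quadratic form on $\HH$, invariant under isometries. In particular, distinct $G$-isotypic components on $\Mb_j$ are $Q^*$-orthogonal.

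\begin{lemma}\label{le:Qstar}
Let $h\in\HH$.
\begin{enumerate}[(i)]
\item If $\xi$ is a smooth vector field on the regular part with $\Lie_\xi g\in\HH$, then $Q(h+\Lie_\xi g)=Q(h)$.
\item If $\ell_g(h)=0$ weakly on the regular part, then $Q^*(h)=Q(h)$.
\item The negative spectrum of $\Delta_L$ is discrete, and $Q^*$ is negative definite on the span of the corresponding eigentensors.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $g$ is a critical point of a diffeomorphism invariant functional, $Q(\Lie_\xi g,\cdot)$ vanishes on tensors with compact support in the regular part. Density gives (i), and (ii) follows in the same way.

The curvature tends to zero at infinity, so the essential spectrum lies in $[0,\infty)$. Let $h\in H^1\subset\HH$ be an eigentensor with negative eigenvalue. Then $\tr h$ and $\dvg h$ are $L^2$-solutions of the same eigenvalue equation for $\n^*\n$, so they vanish. On the span of such tensors, we get $Q^*(h)=(\Delta_Lh,h)_{L^2}$.
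\end{proof}

\section{Monotonicity in the frequency}\label{sec:static}

We work on $\Mb$. Let $\theta$ be one of the two angles, and let $X$, $B$ and $N$ be the corresponding slice, its boundary and the length of $\partial_\theta$. Then $g=\gamma+N^2d\theta^2$ for a metric $\gamma$ on $X$, and
\begin{equation}\label{eq:static}
\n^2N=N\Ric_\gamma,\qquad\Delta N=0,\qquad\scal_\gamma=0.
\end{equation}
In this section, $\n$ and $\Delta$ refer to $\gamma$, and all tensors have a fixed frequency $m'\geq0$ in the other angle. Our goal is the following:

\begin{prop}[Monotonicity]\label{prop:mono}
Assume that either
\begin{enumerate}[(i)]
\item $Q^*\geq0$ on tensors of frequency $1$ in $\theta$, or
\item $m'\neq0$ and $Q^*\geq0$ on tensors of frequency $0$ in $\theta$.
\end{enumerate}
Then $Q^*\geq0$ on tensors of any frequency $m\geq1$ in $\theta$.
\end{prop}

\subsection{Kinetic and potential energy}

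A tensor of frequency $m$ which is invariant under $\theta\mapsto-\theta$ has the form
\[
h_m(k,n,b):=(k+2nN^2d\theta^2)\cos m\theta+(b\otimes d\theta+d\theta\otimes b)\sin m\theta,
\]
with a symmetric $2$-tensor $k$, a function $n$ and a one-form $b$ on $X$. For $m=0$, we omit $b$. For $m\geq1$, the anti-invariant tensors are rotations of the invariant ones and are $Q^*$-orthogonal to them. So it suffices to consider the invariant ones.

We call $(k,n,b)$ \emph{admissible} if $k$, $n$ and $b/N$ are smooth on $X$, vanish on $B$, and are $O(r^{-1})$ with first derivatives $O(r^{-2})$. Then $h_m(k,n,b)$ is locally Lipschitz and lies in $\HH$, for every $m\geq0$. Define
\[
\KK(P):=\int_XN^{-1}\big(|P|^2-(\tr P)^2\big),\qquad\ell_\gamma(k):=\dvg\dvg k-\Delta\tr k-\ldr{\Ric_\gamma,k},
\]
and let $D(k):=\frac d{dt}\big|_{t=0}\Delta_{\gamma+tk}N$. We identify one-forms and vector fields on $X$.

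\begin{lemma}\label{le:adm}
Let $(k,n,b)$ be admissible and $P:=mk+\Lie_b\gamma$. Then
\begin{align}
Q(h_m(k,n,b))&=\pi\KK(P)+\tfrac12Q(h_0(k,n))&&\text{for }m\geq1,\label{eq:adm}\\
\ell_g(h_m(k,n,b))&=\Big(\ell_\gamma(k)-\frac2N\big(\Delta(Nn)+D(k)\big)+\frac{m\tr P}{N^2}\Big)\cos m\theta&&\text{for }m\geq0.\label{eq:ell}
\end{align}
If $\ell_\gamma(k)=0$, then $Q(h_0(k,n))$ does not depend on $n$.
\end{lemma}

\begin{proof}
Consider a metric whose level sets of $\theta$ have induced metric $\gamma$, lapse $N$, unit normal $e$ and second fundamental form $A$. Its scalar curvature is
\[
\scal_\gamma-2N^{-1}\Delta N-2e(\tr A)-|A|^2-(\tr A)^2,
\]
which equals $\scal_\gamma+(\tr A)^2-|A|^2$ up to a divergence. For $g+th_m(k,n,b)$, we have $A=-tP\sin(m\theta)/(2N)+O(t^2)$. This gives \eqref{eq:ell}. For data with compact support in $X\setminus B$, it also gives \eqref{eq:adm} and
\[
Q(h_0(k,n))=Q(h_0(k,0))-8\pi\int_XNn\,\ell_\gamma(k).
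\]
By locality, the last identity only needs $n$ to have such support. Now cut off admissible data on $\{\epsilon\leq N\leq2\epsilon\}$ and on $\{R\leq r\leq2R\}$. As $\epsilon\to0$ and $R\to\infty$, the tensors converge in $\HH$ and $P$ converges in $L^2(X,N^{-1}dV)$. The assertions follow.
\end{proof}

For a function $\alpha$ on $X$, \eqref{eq:static} gives
\[
E_\alpha:=\Lie_{N\n\alpha-\alpha\n N}\gamma=2N(\n^2\alpha-\alpha\Ric_\gamma),\qquad\tr E_\alpha=2N\Delta\alpha.
\]

\begin{lemma}[The kinetic energy]\label{le:kinetic}
Let $P$ be rapid, with $P|_B=0$ and $\ell_\gamma(P)=0$. Then $\KK(P)\geq0$. Moreover, $\KK(P+E_\alpha)=\KK(P)$ if $\alpha|_B=0$ and $\alpha$ is rapid up to a constant.
\end{lemma}

\begin{proof}
We have $E_\alpha-(\tr E_\alpha)\gamma=2N\ell_\gamma^*\alpha$, where $\ell_\gamma^*$ is the formal adjoint. Hence
\[
\KK(P+E_\alpha)-\KK(P)=2\int_X\ldr{2P+E_\alpha,\ell_\gamma^*\alpha}=2\int_X\alpha\,\ell_\gamma(2P+E_\alpha)=0.
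\]
Here, $\ell_\gamma$ annihilates Lie derivatives of $\gamma$, because $\scal_\gamma=0$. There are no boundary terms on $B$, where both $\alpha$ and $2P+E_\alpha$ vanish. Those at infinity are $O(r^{-2})$. By Lemma \ref{le:poisson}, we can choose $\alpha$ with $\Delta\alpha=-\tr P/(2N)$. Then $P+E_\alpha$ is trace-free, so $\KK(P)\geq0$.
\end{proof}

\begin{cor}\label{cor:odd}
On every $\Mb_j$, we have $Q^*\geq0$ on tensors of frequency $0$ in $\theta$ which are anti-invariant under $\theta\mapsto-\theta$.
\end{cor}

\begin{proof}
By density, we may assume that $h$ is tangent to $\gamma+N^2(d\theta+t\eta)^2$ for a one-form $\eta$ with compact support in the regular part. The scalar curvature of this metric is $-\frac{t^2}2N^2|d\eta|^2$, and its volume form does not depend on $t$. So $Q^*(h)\geq Q(h)\geq0$.
\end{proof}

\subsection{Lowering the frequency}

For a vector field $Y$ and a function $f$ on $X\setminus B$, one computes
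\begin{equation}\label{eq:gauge}
\Lie_{Y\cos\theta+f\sin\theta\,\partial_\theta}\,g=h_1\big(\Lie_Y\gamma,\;Y(\log N)+f,\;N^2df-Y\big).
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:mono}]
By density, we may assume that $h=h_m(k_0,n_0,b)$, with data compactly supported in $X\setminus B$. Since $\ell_\gamma^*N=0$, we have $\int_XN\ell_\gamma(k_0)=0$. Lemma \ref{le:poisson} thus gives a rapid $\psi$ with $4\Delta\psi=\ell_\gamma(k_0)$ and $\psi|_B=0$. Then $k:=k_0+2\psi\gamma$ satisfies $\ell_\gamma(k)=0$, and Lemma \ref{le:kinetic} applies to $P:=k+m^{-1}\Lie_b\gamma$. By Lemma \ref{le:adm},
\begin{equation}\label{eq:lower}
Q^*(h)\geq Q(h+2\psi\cos(m\theta)g)=\pi m^2\KK(P)+\tfrac12Q(h_0(k,0))\geq Q(\hat h),
\end{equation}
where $\hat h:=h_1(k,0,b/m)$. It remains to prove that $Q(\hat h)\geq0$.

In case (i), we use Lemma \ref{le:poisson} to solve
\[
\Delta\alpha=D(k)-\frac{\tr P}{2N},\qquad\alpha|_B=0.
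\]
The tensor $h':=h_1\big(k,0,b/m+N^2d(\alpha/N)\big)$ has admissible data, and passing from $\hat h$ to $h'$ replaces $P$ by $P+E_\alpha$. So $\ell_g(h')=0$ by \eqref{eq:ell}. Lemmas \ref{le:kinetic} and \ref{le:Qstar} give $Q(\hat h)=Q(h')=Q^*(h')\geq0$.

In case (ii), let $\alpha$ be the rapid solution of $\Delta\alpha=D(k)$ with the Neumann condition. We apply \eqref{eq:gauge} with $Y=\alpha\n N-N\n\alpha$ and $f=-\alpha/N$. The Lie derivative is $h_1(-E_\alpha,n,0)$, where
\[
n=\frac{Y(N)-\alpha}N=\alpha\,\frac{|\n N|^2-1}N-\ldr{\n N,\n\alpha}.
\]
By \eqref{eq:static}, $|\n N|^2-1=O(N^2)$ near $B$. So $n|_B=0$ and the data are admissible. Put $h':=h_0(k-E_\alpha,n)$. Lemmas \ref{le:Qstar}, \ref{le:adm} and \ref{le:kinetic} give
\[
Q(\hat h)=Q\big(h_1(k-E_\alpha,n,b/m)\big)=\pi\KK(P-E_\alpha)+\tfrac12Q(h')\geq\tfrac12Q(h').
\]
Differentiating $\Delta N=0$ along $Y$ gives $\Delta(Y(N))+D(\Lie_Y\gamma)=0$. Hence
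\[
\Delta(Nn)+D(k-E_\alpha)=D(k)-\Delta\alpha=0.
\]
Thus $\ell_g(h')=0$ and $Q(h')=Q^*(h')\geq0$.
\end{proof}

\section{The two lowest frequencies}\label{sec:low}

\subsection{Invariant tensors}

The basic positivity statement is the following:

\begin{lemma}\label{le:brill}
Let $h\in\HH$ be bounded and of the form
\begin{equation}\label{eq:weyl}
h=2\lambda g_\Sigma+2\delta\,(a_1^2d\phi_1^2-a_2^2d\phi_2^2),
\end{equation}
where $\lambda,\delta$ are functions of $(\rho,z)$. Then $Q(h)\geq0$.
\end{lemma}

\begin{proof}
Cutoffs $\chi(\rho)$ preserve the form \eqref{eq:weyl}, so we may assume that $h$ has compact support in the regular part. For arbitrary functions $U$ and $\nu$, the metric \eqref{eq:metric} satisfies
\[
\scal\,dV=\Big(-2\rho\Delta_0\nu-2\rho(U_\rho^2+U_z^2)+\frac1{2\rho}\Big)d\rho\,dz\,d\phi_1d\phi_2.
\]
Replacing $(\nu,U)$ by $(\nu+t\lambda,U+t\delta)$ shows that $Q(h)=8\int|\n\delta|^2$.
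\end{proof}

We identify a vector field $V^z\partial_z+V^\rho\partial_\rho$ with the function $V=V^z+iV^\rho$. Let $k_\Sigma$ be a symmetric $2$-tensor on the half-plane. The condition that $k_\Sigma+\Lie_Vg_\Sigma$ is a multiple of $g_\Sigma$ is an equation
\begin{equation}\label{eq:dbar}
\bar\partial V=\mu,
\end{equation}
where $\mu$ depends pointwise and linearly on the trace-free part of $k_\Sigma$.

\begin{prop}\label{prop:invariant}
Consider the tensors in $\HH$ on $M_j$ which lift to $G$-invariant tensors. Any subspace of these on which $Q^*$ is negative definite has dimension at most $j-1$.
\end{prop}

\begin{proof}
By density, it suffices to consider tensors with compact support in the regular part. They lift to
\[
h=k_\Sigma+2n_1a_1^2d\phi_1^2+2n_2a_2^2d\phi_2^2,
\]
where $k_\Sigma$ and $n_1+n_2$ have period $j\pi$. Extend $\mu$ by $\mu(\bar w)=\overline{\mu(w)}$, and convolve it on $\C/j\pi\Z$ with $(j\pi)^{-1}\cot(w/j)$. This gives a solution $V$ of \eqref{eq:dbar} which is real on $\R$, holomorphic near $\R$, and tends exponentially to a constant as $\rho\to\infty$. After adding a real constant, $V(0)=0$.

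Assume the $j-1$ linear conditions $V(\pi)=\dots=V((j-1)\pi)=0$. We claim that $Q^*(h)\geq0$, which will finish the proof.

Near the interval $(-\pi,\pi)$, we can write $V=wR(w)$ with $R$ holomorphic and real on $\R$. In the coordinates \eqref{eq:xy}, $\Re R$ and $\Im R/(xy)$ are even. In the coordinate $\zeta$, the vector field is given by $V/\zeta=\zeta R/2$. It is thus a combination of $x\partial_x$ and $y\partial_y$ with even coefficients. The same holds at every corner. Hence $V$ is a smooth vector field on $M_j$, and
\[
\psi:=-\tfrac12(n_1+n_2+V^\rho/\rho)
\]
is a smooth function. By \eqref{eq:kasner}, $\Lie_Vg$ and $\psi g$ are $O(\rho^{-1})$ and lie in $\HH$. The tensor $h+\Lie_Vg+2\psi g$ has the form \eqref{eq:weyl}. Lemmas \ref{le:Qstar} and \ref{le:brill} now prove the claim.
\end{proof}

\subsection{Frequency one}

\begin{prop}\label{prop:one}
On $\Mb$, we have $Q^*\geq0$ on tensors with frequencies $(1,0)$.
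\end{prop}

\begin{proof}
We use the notation of Section \ref{sec:static} with $\theta=\phi_1$ and $N=a_1$. By Corollary \ref{cor:odd}, we may assume that $h$ is invariant under $\phi_2\mapsto-\phi_2$. By density, we may then take
\[
h=h_1(k,n_1,b),\qquad k=k_\Sigma+2n_2a_2^2d\phi_2^2,
\]
where $k_\Sigma,n_1,n_2,b$ are compactly supported on the open half-cylinder $\Sigma=\{\rho>0\}/2\pi\Z$. Let $P:=k+\Lie_b\gamma$.

We will choose a vector field $V$ and a function $\psi$ on $\Sigma$, and put
\begin{equation}\label{eq:f}
f:=-n_1-n_2-2\psi-V^\rho/\rho,\qquad\xi:=V\cos\theta+f\sin\theta\,\partial_\theta.
\end{equation}
By \eqref{eq:gauge}, $h':=h+2\psi\cos\theta\,g+\Lie_\xi g$ equals $h_1(k',n',b')$, where
\[
k'=k+2\psi\gamma+\Lie_V\gamma,\qquad n'=n_1+\psi+V(\log a_1)+f,\qquad b'=b-V+a_1^2df.
\]
If $V$ solves \eqref{eq:dbar}, then $h_0(k',n')$ has the form \eqref{eq:weyl}, by the choice of $f$. Note also that
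\[
P':=k'+\Lie_{b'}\gamma=P+2\psi\gamma+\Lie_{a_1^2\n f}\gamma.
\]

\emph{Step 1: The Riemann--Hilbert problem.} Let $q$ be a holomorphic square root of $-\sin w$ on the upper half-plane. It satisfies $q(w+2\pi)=-q(w)$ and $|q|=O(e^{\rho/2})$. Extend $\mu/q$ to the lower half-plane by conjugate reflection, and convolve it over one period with $(2\pi\sin(w/2))^{-1}$. The result $Z$ satisfies $\bar\partial Z=\mu/q$ and $Z(w+2\pi)=-Z(w)$. It is real on $\R$ and $O(e^{-\rho/2})$ at infinity.

Thus $V:=qZ$ is a bounded periodic solution of \eqref{eq:dbar}. Being holomorphic for large $\rho$, it tends exponentially to a constant. It is normal to the boundary where $a_1=0$ and tangent to it where $a_2=0$. More precisely, near $(-\pi,\pi)$ we have $V/\zeta=iR(w)$, with $R$ holomorphic and real on $\R$. This means that
\begin{equation}\label{eq:Vlocal}
V=(\Re R)\,\partial_x-(\Im R)\,\partial_y,\qquad\frac{V^\rho}\rho=\frac{\Re R}x-\frac{\Im R}y.
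\end{equation}

\emph{Step 2: The conformal factor.} Let $P'_\Sigma$ be the restriction of $P'$ to $T\Sigma$, and let $P'_{22}$ be its value on the unit vector along $\partial_{\phi_2}$. There are no mixed components. We choose $\psi$ such that
\begin{equation}\label{eq:slicing}
\tr P'_\Sigma+2P'_{22}=0.
\end{equation}
Since $a_1a_2=\rho$ is $\Delta_0$-harmonic, the contribution of $\Lie_{a_1^2\n f}\gamma$ to the left hand side is
\[
2a_2^{-2}\dvg_{g_\Sigma}(\rho^2\n f)=2a_2^{-2}e^{-2\nu}\rho\,\Delta_0(\rho f).
\]
The contribution of $2\psi\gamma$ is $8\psi$. We insert \eqref{eq:f} and note that $\Delta_0V^\rho$ has compact support in $\Sigma$. For $\Psi:=\rho\psi$, equation \eqref{eq:slicing} becomes
\begin{equation}\label{eq:Psi}
-\Delta_0\Psi+2e^{2\nu}a_1^{-2}\Psi=F,
\end{equation}
where $F\in C_c^\infty(\Sigma)$ does not depend on $\psi$.

The potential is positive, so \eqref{eq:Psi} has a solution in the completion of $C_c^\infty(\Sigma)$ in the energy norm. At infinity, the potential is comparable to $\rho^{-3/2}$, which dominates $\rho^{-2}$. The weighted estimate in the proof of Lemma \ref{le:poisson} (i) therefore shows that $\Psi$ is rapid at infinity.

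We claim that $\psi/x$ is even. Near the boundary, Lemma \ref{le:regular} turns \eqref{eq:Psi} into
\[
(\partial_x^2+\partial_y^2)\Psi=2x^{-2}e^{2\sigma-2H}\Psi=(2x^{-2}+v)\Psi,
\]
with $v$ even. Writing $\Psi=x^2y\,u$, we get
\[
u_{xx}+\frac4xu_x+u_{yy}+\frac2yu_y=vu.
\]
This is the equation $\Delta u=vu$ on an open subset of $\R^5\times\R^3$, for a function of the two radii. For test functions, we have
\[
\int(\Psi_x^2+\Psi_y^2+2x^{-2}\Psi^2)\,dx\,dy=\int(u_x^2+u_y^2)\,x^4y^2\,dx\,dy.
\]
Hence $u\in H^1_{loc}$ on this subset of $\R^8$. The sets $\{x=0\}$ and $\{y=0\}$ have zero capacity, so $u$ is a weak solution across them. It is therefore smooth, and $\psi/x=u$ is even.

\emph{Step 3: Admissibility.} By Step 2, $\psi\cos\theta=u\,x\cos\theta$ is smooth. By \eqref{eq:f} and \eqref{eq:Vlocal}, we have
\[
\xi=\Re R\Big(\cos\theta\,\partial_x-\frac{\sin\theta}x\partial_\theta\Big)-\frac{\Im R}{xy}\,x\cos\theta\;y\partial_y+\Big(\frac{\Im R}{xy}-2u\Big)x\sin\theta\;\partial_\theta
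\]
near $\{\rho=0\}$. Each term is a smooth vector field on $\C^2$. The corner $w=\pi$ is treated in the same way, after the reflection $z\mapsto\pi-z$. So $h'$ is smooth on $\Mb$.

At a point of $B$, a smooth tensor of frequency one has only mixed normal-tangential components. As $h'$ is invariant under $\theta\mapsto-\theta$, these are determined by $k'(\partial_x,\cdot)|_{TB}$. This vanishes, because $k'$ is diagonal in the coordinates $(x,y,\phi_2)$. Hence $h'=0$ on $B$. The required decay follows from \eqref{eq:kasner}, since $V$ tends to a constant and $\psi$ is rapid. So $(k',n',b')$ is admissible.

\emph{Step 4: Conclusion.} Let $\mathring P'_\Sigma$ be the trace-free part of $P'_\Sigma$. By \eqref{eq:slicing},
\[
|P'|^2-(\tr P')^2=|\mathring P'_\Sigma|^2+2(P'_{22})^2\geq0.
\]
Lemmas \ref{le:Qstar}, \ref{le:adm} and \ref{le:brill} now give
\[
Q^*(h)\geq Q(h')=\pi\KK(P')+\tfrac12Q(h_0(k',n'))\geq0.\qedhere
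\]
\end{proof}

\begin{cor}\label{cor:charged}
On $\Mb$, we have $Q^*\geq0$ on tensors with frequencies $(m_1,m_2)\neq(0,0)$.
\end{cor}

\begin{proof}
Propositions \ref{prop:one} and \ref{prop:mono} (i) cover $(m_1,0)$ for $m_1\geq1$. Proposition \ref{prop:mono} (ii), with $\theta=\phi_2$, then covers $(m_1,m_2)$ for $m_1,m_2\geq1$. The case $(0,m_2)$ follows by applying $\tau$.
\end{proof}

\section{Stability and instability of the quotients}\label{sec:proofs}

\subsection{Longer periods}

We now remove the restriction to the period $2\pi$.

\begin{prop}\label{prop:doubling}
On every $\Mb_j$, we have $Q^*\geq0$ on tensors with frequencies $(m_1,m_2)\neq(0,0)$.
\end{prop}

\begin{proof}
Let $h$ be smooth with compact support. Since $\ell_g(\psi g)=-3\Delta\psi$, Lemma \ref{le:poisson} gives a rapid $\psi$ such that $\hat h:=h+\psi g$ satisfies $\ell_g(\hat h)=0$.

We next change the gauge so that all mirrors stay minimal to first order. Let $S$ be a mirror with unit normal $e$, and let $\beta:=\hat h(e,\cdot)|_{TS}$. By Lemma \ref{le:poisson}, there is a rapid function $\eta$ on $S$ with
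\[
2\Delta_S\eta=\tr_S\n_e\hat h-2\dvg_S\beta.
\]
Choose a rapid vector field $\xi$, with the same frequencies, such that $\xi=\eta e$ and $\n_e\xi=-\n^S\eta-\beta$ along each mirror. Since $S$ is totally geodesic and $\Ric=0$, we have along $S$
\[
(\Lie_\xi g)(e,\cdot)|_{TS}=-\beta,\qquad\tr_S\n_e\Lie_\xi g=2\dvg_S\n_e\xi.
\]
So $h':=\hat h+\Lie_\xi g$ satisfies $h'(e,\cdot)|_{TS}=0$ and $\tr_S\n_eh'=0$. In particular,
\begin{equation}\label{eq:flux}
(\dvg h'-d\tr h')(e)=\dvg_S\big(h'(e,\cdot)|_{TS}\big)-\tr_S\n_eh'=0.
\end{equation}

The mirrors cut $\Mb_j$ into $2j$ cells $\Omega$. Each mirror is fixed by an isometric reflection commuting with $G$, so the double of each cell is $\Mb$. Extend $h'|_\Omega$ by reflection to a tensor $h_\Omega$ on $\Mb$. It is continuous, because $h'(e,\cdot)|_{TS}=0$. Hence it lies in $\HH$, and it has frequencies $(m_1,m_2)$. By \eqref{eq:flux}, $\ell_g(h_\Omega)=0$ holds weakly across the mirrors. Lemma \ref{le:Qstar} and Corollary \ref{cor:charged} give $Q(h_\Omega)=Q^*(h_\Omega)\geq0$. The integrand in \eqref{eq:Q} involves only first derivatives, so
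\[
Q^*(h)\geq Q(h')=\frac12\sum_\Omega Q(h_\Omega)\geq0.\qedhere
\]
\end{proof}

\subsection{The double cover}

To produce an unstable direction, we compose a self-dual with an anti-self-dual form, in the spirit of \cite{BO}.

\begin{lemma}\label{le:unstable}
The manifold $M_2$ is unstable.
\end{lemma}

\begin{proof}
Since $\partial_{\phi_1}$ is a Killing field of a Ricci-flat metric, $\omega:=d(a_1^2d\phi_1)$ is closed and coclosed. Hence its self-dual and anti-self-dual parts $\omega^\pm$ are harmonic. As $\omega\wedge\omega=0$, we have $|\omega^+|^2=|\omega^-|^2=:p$. This function is comparable to $r^{-2/3}$ at infinity, so it is not constant.

Identify the trace-free symmetric $2$-tensors with $\Lambda^+\otimes\Lambda^-$, and put $h:=\omega^+\otimes\omega^-$. Since $(\tau^2)^*\omega=-\omega$, the tensor $h$ descends to $M_2$, and $h\in\HH$. The curvature operator preserves $\Lambda^\pm$. So the curvature term of $\Delta_L$ is the sum of the Weitzenb\"ock terms of the two factors, and
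\[
\Delta_Lh=-2\sum_i\n_{e_i}\omega^+\otimes\n_{e_i}\omega^-,\qquad\ldr{\Delta_Lh,h}=-\tfrac12|dp|^2.
\]
Integration by parts has a boundary term of order $r^{-4/3}$, and gives $\int(|\n h|^2-2\ldr{\mathring Rh,h})<0$. By density, this also holds for some tensor with compact support.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thm:index}]
Let $\mathcal E$ be the span of the eigentensors on $M_j$ with negative eigenvalue. We lift them to the finite cover $\Mb_{2j}$, where $\Delta_L$ commutes with $G$. By Proposition \ref{prop:doubling} and Corollary \ref{cor:odd}, $Q^*\geq0$ on every non-trivial $G$-isotypic component. By Lemma \ref{le:Qstar} (iii), such a component contains no eigentensor with negative eigenvalue. This proves (i).

As $Q^*$ is negative definite on $\mathcal E$, Proposition \ref{prop:invariant} now gives $\dim\mathcal E\leq j-1$, which is (ii). Assertion (iii) follows from (ii) and Lemma \ref{le:unstable}.
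\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Combine Proposition \ref{prop:geometry} with Theorem \ref{thm:index} (ii) for $j=1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:heat}]
Consider $M\times\R^{n-4}$. Its Lichnerowicz Laplacian is $\n^*\n$ of the flat factor plus a direct sum of operators on $M$. These are $\Delta_L$ and copies of $\n^*\n$ on one-forms and functions, all of which are non-negative. The restricted holonomy group is $\mathrm{SO}(4)$, whose lift fixes no non-zero spinor. On the double cover $M_2\times\R^{n-4}$, the bottom of the spectrum is negative by Theorem \ref{thm:index} (iii). The assertions follow from the spectral theorem.
\end{proof}

\begin{thebibliography}{KRWY24}

\bibitem[Ach20]{Ach20} B.~S. Acharya, \emph{Supersymmetry, Ricci flat manifolds and the string landscape}, J. High Energy Phys. (2020), no.~8, 128.

\bibitem[BKN89]{BKN89} S. Bando, A. Kasue and H. Nakajima, \emph{On a construction of coordinates at infinity on manifolds with fast curvature decay and maximal volume growth}, Invent. Math. \textbf{97} (1989), 313--349.

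\bibitem[Bes87]{Bes87} A.~L. Besse, \emph{Einstein manifolds}, Springer, 1987.

\bibitem[BO23]{BO} O. Biquard and T. Ozuch, \emph{Instability of conformally K\"ahler, Einstein metrics}, arXiv:2310.10109.

\bibitem[Bri59]{Bri59} D.~R. Brill, \emph{On the positive definite mass of the Bondi--Weber--Wheeler time-symmetric gravitational waves}, Ann. Physics \textbf{7} (1959), 466--483.

\bibitem[BD68]{BD68} D.~R. Brill and S. Deser, \emph{Variational methods and positive energy in general relativity}, Ann. Physics \textbf{50} (1968), 548--570.

\bibitem[DWW05]{DWW05} X. Dai, X. Wang and G. Wei, \emph{On the stability of Riemannian manifold with parallel spinors}, Invent. Math. \textbf{161} (2005), 151--176.

\bibitem[GL80]{GL80} M. Gromov and H.~B. Lawson, \emph{Spin and scalar curvature in the presence of a fundamental group. I}, Ann. of Math. \textbf{111} (1980), 209--230.

\bibitem[GPY82]{GPY82} D.~J. Gross, M.~J. Perry and L.~G. Yaffe, \emph{Instability of flat space at finite temperature}, Phys. Rev. D \textbf{25} (1982), 330--355.

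\bibitem[KRWY24]{KRWY24} M. Khuri, M. Reiris, G. Weinstein and S. Yamada, \emph{Gravitational solitons and complete Ricci flat Riemannian manifolds of infinite topological type}, Pure Appl. Math. Q. \textbf{20} (2024).

\bibitem[KN94]{KN94} D. Korotkin and H. Nicolai, \emph{A periodic analog of the Schwarzschild solution}, arXiv:gr-qc/9403029.

\bibitem[Kr\"o17]{Kro17} K. Kr\"oncke, \emph{Stable and unstable Einstein warped products}, Trans. Amer. Math. Soc. \textbf{369} (2017), 6537--6563.

\bibitem[KP20a]{KPa} K. Kr\"oncke and O.~L. Petersen, \emph{Long-time estimates for heat flows on asymptotically locally Euclidean manifolds}, arXiv preprint, 2020.

\bibitem[KP20b]{KPb} K. Kr\"oncke and O.~L. Petersen, \emph{Convergence of the Ricci flow to Ricci-flat ALE manifolds and positive scalar curvature rigidity}, arXiv:2009.11854.

\bibitem[LS26]{LS} M. Li and S. Sun, \emph{Compact toric Einstein four-manifolds}, arXiv:2610.10425.

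\bibitem[Mon86]{Mon86} V. Moncrief, \emph{Reduction of Einstein's equations for vacuum space-times with spacelike $U(1)$ isometry groups}, Ann. Physics \textbf{167} (1986), 118--142.

\bibitem[Mye87]{Mye87} R.~C. Myers, \emph{Higher-dimensional black holes in compactified space-times}, Phys. Rev. D \textbf{35} (1987), 455--466.

\bibitem[Ozu26]{Ozu} T. Ozuch, \emph{Stability of gravitational instantons with a bounded Killing vector field}, arXiv:2608.31008.

\bibitem[PW15]{PW15} K. Prabhu and R.~M. Wald, \emph{Black hole instabilities and exponential growth}, Comm. Math. Phys. \textbf{340} (2015), 253--290.

\bibitem[Wan91]{Wan91} M.~Y. Wang, \emph{Preserving parallel spinors under metric deformations}, Indiana Univ. Math. J. \textbf{40} (1991), 815--844.

\end{thebibliography}

\end{document}
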